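\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[margin=0.95in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\myparagraph}[1]{\medskip\noindent{\bf #1~~}}

\begin{document}

\title{\Large\bf Approximating the Ising Partition Function:\\ from Exponent $2$ to Exponent $4/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Simulated annealing approximates the partition function of a rapidly mixing spin system on $n$ vertices, with relative error $\eps$, in time about $n^2/\eps^2$. Its number of samples is optimal, and the known ways around it give an exponent of $n$ that tends to $2$ as the maximum degree $\Delta$ grows. We give an algorithm with exponent $4/3$. For the Ising model with arbitrary fields, and with couplings below the tree uniqueness threshold by any fixed margin, it takes time $\Delta n^{4/3}\eps^{-2/3}(n/\eps)^{o(1)}$ on every graph with $\Delta=\omega(\ln(n/\eps))$. For $\Delta\ge(n/\eps^2)^{1/3}$ the time drops to $\tO(\Delta n)$. Exponents arbitrarily close to $4/3$ are also obtained for large constant degree and girth of order $\ln\ln(n/\eps)$, and on all graphs for soft pairwise spin systems at sufficiently high temperature. The algorithm learns a sparse table of cumulants and uses it as a control variate shared by all vertices. We also prove that estimating the marginals one at a time, without sharing, takes time $n^{2-O(1/\ln\Delta)}$.
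\end{abstract}

\section{Introduction}
The standard way to approximate a partition function is to reduce the task to sampling, and the cost of this reduction is now well understood. Consider Gibbs distributions with energies in $\{0\}\cup[1,H_{\max}]$, and let $q$ be the logarithm of the ratio of the partition functions at two temperatures. Improving on~\cite{SVV,Huber}, Kolmogorov~\cite{Kol} showed that $O(q\eps^{-2}\ln H_{\max})$ samples determine the ratio within a factor $1+\eps$. He also showed that $\Omega(q\eps^{-2})$ samples are needed if only their energies are observed. Guo et al.~\cite{GLYYZ} recently closed the gap for $\ln H_{\max}\le q$.

In a spin system on $n$ vertices, $q$ is typically of order $n$ and a sample has $n$ coordinates. The reduction therefore takes time $n^2/\eps^2$ even with a linear-time sampler. This paper shows that counting can be much cheaper.

Our main object is the Ising model on $V=\{1,\ldots,n\}$. It is given by a symmetric real matrix $J$ with zero diagonal and a vector of external fields $h\in\R^V$:
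\begin{equation}\label{eq:ising}
\mu(x)=\frac{\exp\left(\frac12x^\top Jx+h^\top x\right)}{Z(J,h)}\qquad\text{for }x\in\{-1,+1\}^V .
\end{equation}
The nonzero entries of $J$ define a graph, whose maximum degree is at most $\Delta\ge1$. We measure the strength of the interaction by $\|J\|=\max_v\sum_u|J_{vu}|$. If $\|J\|\le1-\delta$ for a constant $\delta>0$, then Dobrushin's condition holds and the Glauber dynamics mixes in $O(n\ln n)$ steps. The usual implementation of annealing then needs time $\Delta n^2/\eps^2$, up to logarithms.

\begin{example}\label{ex:graph}
Let $J_{uv}=\pm\beta$ on the edges of a graph of maximum degree $\Delta$. The \emph{tree uniqueness threshold} is $(\Delta-1)\tanh\beta=1$. For fixed $\Delta\ge3$, approximating $Z$ beyond it is NP-hard under randomized reductions, already for negative couplings and $h=0$~\cite{SlySun,GSV}. If $(\Delta-1)\tanh\beta\le1-2\delta$ and $\Delta$ is large, then $\|J\|\le\Delta\beta\le1-\delta$.
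\end{example}

Two recent papers get below quadratic time. Anand et al.~\cite{AFFGW} did so for the hard-core model at small fugacity and for certain planar graphs. Chen, Chen, Liu and Zhang~\cite{CCLZ} obtained time $(n/\eps)^{2-c}$ for many models with fast perfect marginal samplers, including Example~\ref{ex:graph} with $\beta$ up to about $1/(4\Delta)$. The saving $c$ depends on the degree; in their reduction for two-spin systems it is of order $1/\ln\Delta$. Among deterministic algorithms, correlation decay~\cite{Weitz} has an exponent of order $\ln\Delta$, and Yin and Zhang~\cite{YinZhang} recently reached time $(n/\eps)^{O_\delta(1)}$ for $h=0$. To our knowledge, no bound $n^{2-c}$ with $c>0$ independent of $\Delta$ was known for any constant value of $\|J\|$, however small.

\myparagraph{Formal description}
Let $n\ge2$, $\eps\in(0,1/2]$ and $L=\lceil\ln(n/\eps)\rceil$. To \emph{approximate $Z$} means to output a number that is within a factor $1+\eps$ of $Z$ with probability at least $3/4$. Running times are expected numbers of unit-cost operations on real numbers, including $\exp$, $\ln$ and drawing a uniform random number. The notation $\tO$ hides powers of $L$.

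Our main result, Theorem~\ref{th:main}, assumes that $\|J\|\le1-\delta$ and that the $L$ largest absolute values in each row of $J$ sum to at most $\kappa$, where $\kappa$ is small. It approximates $Z$ in time
\begin{equation}\label{eq:time}
\tO\left(\Delta\, n^{4/3}\eps^{-2/3}\cdot(n/\eps)^{C/\ln(1/\kappa)}\right),
\end{equation}
where $C$ depends only on $\delta$. The fields and the signs of the couplings are arbitrary. This bound and its variants give the following results.
\begin{itemize}
\item \emph{Up to the threshold.} In Example~\ref{ex:graph} with a fixed margin $\delta$ we can take $\kappa=L/\Delta$. The time is $\Delta n^{4/3}\eps^{-2/3}(n/\eps)^{o(1)}$ on every graph with $\Delta=\omega(L)$. For large constant $\Delta$ and girth at least $2\log_2(16\Delta L)$, the exponent of $n$ is $4/3+O(1/\ln\Delta)$ (Theorem~\ref{th:main}).
\item \emph{Dense graphs.} If moreover $\Delta\ge(n/\eps^2)^{1/3}$, the time is $\tO(\Delta n)$. On regular graphs this is nearly linear in the input size (Theorem~\ref{th:dense}).
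\item \emph{All graphs at high temperature.} We can always take $\kappa=\|J\|$. So for each $\gamma>0$ the exponent is at most $4/3+\gamma$ once $\|J\|$ is below a constant that does not depend on $\Delta$. This extends to soft pairwise interactions over any fixed alphabet (Theorem~\ref{th:alphabet}).
\end{itemize}
In Section~\ref{sec:lower} we show that the exponent $2-\Theta(1/\ln\Delta)$ cannot be improved by estimating each marginal with a separate local procedure, which is the approach of~\cite{AFFGW,CCLZ}.

\myparagraph{The idea}
The moments of $\mu$ nearly satisfy a contracting linear system, so each of them can be estimated by a short random walk. If all moments are already known with error $\theta$, then the walk has to estimate only a correction of size $\theta$. There are too many moments to store, but they are determined by the cumulants, and only about $n/\theta$ cumulants exceed $\theta$. A variant of the same walk finds those. This lets us halve $\theta$ at a cost of about $n/\theta$ walks. At the end, $n^2\theta^2/\eps^2$ further walks give the expected energy within $\eps$. The two costs balance at $\theta=(\eps^2/n)^{1/3}$.

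Several ingredients are classical. The moment equations come from Callen's identity~\cite{Callen}, and the walk is a dual process in the sense of Holley and Stroock~\cite{HS}. Solving linear systems by random walks is the von Neumann--Ulam method~\cite{FL}, and applying it repeatedly to the residual is due to Halton~\cite{Halton}. A sparse precomputed vector is combined with random walks in bidirectional PageRank estimation~\cite{LBG}. Keeping only the large terms of a cluster expansion is a known heuristic~\cite{CM}. Our contribution is to make these ideas work for a linear system that is too large to write down, by storing its solution through cumulants and locating the large ones in time proportional to their possible number.

\begin{remark}
We do not cover hard constraints, or graphs of bounded degree with short cycles when the couplings are close to the threshold. The constant $C$ is not optimized, and for a fixed small $\Delta$ the earlier algorithms can be faster. We do not know whether $4/3$ is the best exponent.
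\end{remark}

\section{Background and preliminaries}\label{sec:prelim}
We fix $\delta\in(0,1)$ and assume $\|J\|\le1-\delta$. The letter $C$ denotes positive constants that depend only on $\delta$ and may change from line to line. We write $\|Y\|_p$ for the $L^p$ norm of a random variable and $|\omega|$ for the Euclidean norm of a vector. We use the following theorem of A.~Barvinok and N.~Barvinok.

\begin{theorem}[\cite{BB}]\label{th:zeros}
There is $\zeta\in(0,\delta/2]$, depending only on $\delta$, such that $Z(J',h')\ne0$ for all complex couplings $J'$ and fields $h'$ with $\|\operatorname{Re}J'\|\le1-\delta/2$, $\|\operatorname{Im}J'\|\le\zeta$ and $\max_v|\operatorname{Im}h'_v|\le\zeta$.
\end{theorem}

The next bound is a standard consequence of Dobrushin's condition; see~\cite{Follmer}.

\begin{lemma}\label{lem:subgauss}
For $\omega\in\R^V$ and $p\ge1$ we have $\|\omega^\top(x-\E x)\|_p\le C\sqrt p\,|\omega|$.
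\end{lemma}
\begin{proof}
Fix $v$. Run two Glauber chains with $x_v$ frozen to $+1$ and to $-1$, updating the same vertex in both under a maximal coupling. Let $p_u$ be the probability of a disagreement at $u$ under a stationary law of the pair. Since $\tanh$ is $1$-Lipschitz, $p_u\le\sum_{u'}|J_{uu'}|p_{u'}$ for $u\ne v$. Summing gives $\sum_up_u\le1/\delta$. Also $|\Cov(x_u,x_v)|\le p_u$. So for every field $h$ the covariance matrix, which is the Hessian of $\ln Z$ in $h$, has operator norm at most $1/\delta$. Hence $\E\exp(\omega^\top(x-\E x))\le\exp(|\omega|^2/(2\delta))$ for all $\omega$, which implies the claim.
\end{proof}

\subsection{From the partition function to the energy}
Put $U(x)=\frac12x^\top Jx$, and let $\E_\beta$ denote expectation in the model $(\beta J,h)$. Few temperatures are needed for thermodynamic integration.

\begin{lemma}\label{lem:quad}
For a suitable $N\le CL$, the nodes $\beta_i$ and weights $\alpha_i$ of the $N$-point Gauss--Legendre rule on $[0,1]$ satisfy
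$$
\Big|\ln Z(J,h)-\sum_v\ln(2\cosh h_v)-\sum_{i=1}^N\alpha_i\,\E_{\beta_i}[U]\Big|\le\eps/4 .
$$
\end{lemma}
\begin{proof}
Write $Z(\beta)=Z(\beta J,h)$. Then $Z(0)=\prod_v2\cosh h_v$ and $Z'(\beta)/Z(\beta)=\E_\beta[U]$. Take a complex disc of radius $\zeta$ with center $\beta_0\in[0,1]$. On this disc $Z(\beta)\ne0$ by Theorem~\ref{th:zeros}, and $\ln|Z(\beta)/Z(\beta_0)|\le n$ because $|U|\le n$. By the Borel--Carath\'eodory and Cauchy inequalities, $|Z'/Z|\le Cn$ within distance $\zeta/2$ of $[0,1]$. For such an analytic integrand the quadrature error is at most $Cne^{-N/C}$~\cite[Theorem 19.3]{Trefethen}.
\end{proof}

The weights are positive and sum to $1$. It is thus enough to estimate each $\E_{\beta_i}[U]$ within $\eps/4$. From now on we fix one node and write $J$ for $\beta_iJ$, while $U$ keeps the original couplings. All our assumptions on $J$ survive this scaling.

\subsection{Terms and cumulants}\label{sec:terms}
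We center the spins at the mean-field solution. The map $m\mapsto\tanh(h+Jm)$ contracts the maximum norm by a factor $1-\delta$. Iterate it $CL$ times, let $m'$ and $m$ be the last two iterates, and replace $h$ by $h+J(m'-m)$. This changes every probability by a factor of at most $\exp(2n\max_v|m_v-m_v'|)$, and so changes $\E[U]$ by at most $\eps/100$. We may therefore assume that we know a vector $m$ with
$$
m=\tanh g,\qquad\text{where } g=h+Jm .
$$
Define
$$
\xi_v=x_v-m_v,\qquad \xi_S=\prod_{v\in S}\xi_v,\qquad \ell_v=\sum_uJ_{vu}\xi_u .
$$
A \emph{term} is a formal expression $\phi=\ell_v^j\xi_S$ with $j\ge0$ and $S\subseteq V$; the vertex $v$ is dropped when $j=0$. Its \emph{degree} is $\deg\phi=j+|S|$ and its \emph{moment} is $M(\phi)=\E[\phi]$. As a random variable, $|\phi|\le2^{\deg\phi}$. Substituting $x=m+\xi$ gives
\begin{equation}\label{eq:U}
U=\lambda_0+\sum_\phi\lambda_\phi\,\phi,\qquad \Lambda:=\sum_\phi|\lambda_\phi|\le2n,
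\end{equation}
where the coefficients are known and $\phi$ ranges over $O(\Delta n)$ terms of the form $\xi_v$ or $\xi_u\xi_v$.

The \emph{head} of $\ell_v^j\xi_S$ with $j\ge1$ is $\ell_v^j$, and the head of a nonconstant term $\xi_S$ is $\xi_{\min S}$. When we write a term as $Y\xi_S$, we always mean that $Y$ is its head. For $B\subseteq S$, the term $Y\xi_B$ then has the same head.

Let $G(y)=\E[e^{y^\top\xi}]$, and let $\partial_B$ denote the derivative $\prod_{u\in B}\partial/\partial y_u$ at $y=0$. For a random variable $Y$ put
$$
\chi(Y;B)=\partial_B\,\frac{\E[Ye^{y^\top\xi}]}{G(y)} .
$$
The fraction is the expectation of $Y$ under the fields $h+y$, and $\chi(Y;B)$ is the joint cumulant of $Y$ and the spins in $B$. In particular $\chi(Y;\emptyset)=\E[Y]$. Multiplying the fraction by $G(y)$ and applying the product rule gives
\begin{equation}\label{eq:momcum}
M(Y\xi_S)=\sum_{B\subseteq S}\chi(Y;B)\,M(\xi_{S\setminus B}).
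\end{equation}

\begin{lemma}\label{lem:wick}
We have $|\partial_B(1/G)|\le C^{|B|}$. Moreover, $\chi(Y;B)=\E[YW_B]$ for a function $W_B$ of the spins in $B$ with $|W_B|\le C^{|B|}$.
\end{lemma}
\begin{proof}
Let $y$ be a complex vector supported on $B$ with all $|y_u|\le\zeta/2$. By Theorem~\ref{th:zeros}, the function $z\mapsto2\zeta|B|-\ln|G(zy)|$ is harmonic for $|z|<2$. It is nonnegative there because $|\xi_u|\le2$. By Harnack's inequality its value at $1$ is at most three times its value at $0$, so $|G(y)|\ge e^{-4\zeta|B|}$. Take $W_B=\partial_B(e^{y^\top\xi}/G(y))$. Both bounds now follow from Cauchy's inequality on the polydisc.
\end{proof}

\section{Our results}\label{sec:main}
We treat two situations together. Each has a small parameter $\rho$.

\myparagraph{\fbox{Case I: weak couplings}}
For all $v$ and all $|S|\le L$ we have $\sum_{u\in S}|J_{vu}|\le\kappa$, where $\kappa>0$. Here $\rho=\sqrt{8\kappa}$.

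\myparagraph{\fbox{Case II: no short cycles}}
The degree bound $\Delta$ is a constant, $|J_{uv}|\le1/\Delta$ for all $u,v$, and the girth is at least $2\log_2(16\Delta L)$. Here $\rho=3/\sqrt\Delta$. In this case we use only terms of the form $\xi_S$. The constants hidden by $\tO$ may depend on $\Delta$, but the constants $C$ may not.

\medskip
We assume that $\rho$ is smaller than a constant depending only on $\delta$, and set
$$
K=\left\lceil\frac{4L}{\ln(1/\rho)}\right\rceil .
$$
Then $K\le L$ and $\rho^{K/4}\le\eps/n$. We can afford factors $C^K$ in the running time, since
\begin{equation}\label{eq:CK}
C^K\le C'(n/\eps)^{C'/\ln(1/\rho)}
\end{equation}
for another constant $C'$. Call a quantity \emph{negligible} if its absolute value is at most $C^K\rho^{K/2}$. A negligible quantity remains negligible after multiplication by $C^K$. Only finitely many constants occur in the paper, so for small enough $\rho$ all our negligible quantities are at most $\eps/(100n)$. Finally, ``with high probability'' means with probability at least $1-e^{-cL}$, for a constant $c$ as large as we wish.

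\subsection{A linear system for moments and cumulants}
The following lemma is proved in Section~\ref{sec:proofs}. Its case $B=\emptyset$ is a linear system for the moments.

\begin{lemma}\label{lem:system}
There are $a,r\in(0,1]$ and $s\in(0,1/3]$, depending only on $\delta$, with the following property. Put $w(\ell_v^j\xi_S)=a^jr^{|S|}$. For $D\in\{K,4K\}$ there are real matrices $A$ and $(A_u)_{u\in V}$, indexed by the terms of degree at most $2D$, such that for every nonconstant such term $\phi$:
\begin{enumerate}
\item[(a)] For $|B|\le D/2$ there is a negligible $e(\phi,B)$ with
$$
\chi(\phi;B)=\sum_\psi A(\phi,\psi)\,\chi(\psi;B)+\sum_{u\in B}\sum_\psi A_u(\phi,\psi)\,\chi(\psi;B\setminus\{u\})+e(\phi,B).
$$
\item[(b)] $\sum_\psi\big(|A(\phi,\psi)|+s\sum_u|A_u(\phi,\psi)|\big)\,w(\psi)\le(1-\delta/4)\,w(\phi)$.
\item[(c)] The nonzero entries in row $\phi$ of all these matrices can be listed in time $\tO(\Delta)$.
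\end{enumerate}
\end{lemma}

All the weights lie in $[C^{-K},1]$. Using the matrices for $D=4K$, we define the \emph{marking walk}. From a nonconstant term $\phi$ it does one of three things:
\begin{itemize}
\item it moves to $\psi$, with probability $|A(\phi,\psi)|\,w(\psi)/w(\phi)$;
\item it moves to $\psi$ and marks $u$, with probability $s|A_u(\phi,\psi)|\,w(\psi)/w(\phi)$;
\item it dies, with the remaining probability, which is at least $\delta/4$.
\end{itemize}
The walk ends when it reaches the constant term $1$. If no vertex was marked twice, it then outputs the set of marked vertices. Let $p(\phi,B)$ be the probability that the walk from $\phi$ outputs $B$. Large cumulants are likely to be found in this way.

\begin{lemma}\label{lem:find}
Let $Y$ be a head of degree at most $2K$. For $|B|\le2K$ we have $s^{|B|}|\chi(Y;B)|\le p(Y,B)+\tau$, where $\tau\ge0$ is negligible. Consequently,
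\begin{equation}\label{eq:l1}
\sum_{B\subseteq S}s^{|B|}|\chi(Y;B)|\le2\qquad\text{whenever }|S|\le2K .
\end{equation}
\end{lemma}
\begin{proof}
Let $\tau$ be the maximum of $s^{|B|}|\chi(\phi;B)|/w(\phi)-p(\phi,B)$ over $\deg\phi\le8K$ and $|B|\le2K$. For $\phi=1$ this difference is zero, so $\tau\ge0$. For $\phi\ne1$, take absolute values in Lemma~\ref{lem:system}(a), multiply by $s^{|B|}/w(\phi)$, and subtract the decomposition of $p(\phi,B)$ according to the first step. The coefficients in both are the transition probabilities of the walk. This gives
$$
\tau\le(1-\delta/4)\tau+\max_{\phi,B}|e(\phi,B)|/w(\phi),
$$
so $\tau$ is negligible. The first claim follows because $w(Y)\le1$. The sum in~\eqref{eq:l1} is at most $1+4^K\tau\le2$.
\end{proof}

\subsection{Tables of cumulants}
A \emph{table} assigns a number $\hat\chi(Y;B)$ to every nonconstant term $Y\xi_B$ of degree at most $2K$. Only the nonzero entries are stored, in a balanced search tree. The table is \emph{$\theta$-accurate} if $|\hat\chi(Y;B)-\chi(Y;B)|\le\theta$ for all these terms, including those that are not stored.

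A table predicts all moments of degree at most $2K$ through~\eqref{eq:momcum}. We put $\hat M(1)=1$, and for $\phi=Y\xi_S$ we let $\hat M(\phi)$ be the point of $[-2^{\deg\phi},2^{\deg\phi}]$ closest to
$$
\sum_{B\subseteq S}\hat\chi(Y;B)\,\hat M(\xi_{S\setminus B}).
$$
Dynamic programming over the subsets of $S$ computes $\hat M(\phi)$ with $C^K$ lookups.

\begin{lemma}\label{lem:predict}
If the table is $\theta$-accurate, then $|\hat M(\phi)-M(\phi)|\le\theta s^{-\deg\phi}$ for $\deg\phi\le2K$.
\end{lemma}
\begin{proof}
We use induction on the degree. Moving to the closest point of the interval cannot increase the error. So for $\phi=Y\xi_S$ the error is at most
$$
\sum_{B\subseteq S}\theta\,|\hat M(\xi_{S\setminus B})|+\sum_{B\subseteq S}|\chi(Y;B)|\,\theta s^{-|S|+|B|}
\;\le\;3^{|S|}\theta+2\theta s^{-|S|}\;\le\;\theta s^{-|S|-1},
$$
by~\eqref{eq:l1} and $s\le1/3$.
\end{proof}

Next we estimate the error of a prediction. Let $A$ be the matrix for $D=K$, and define the \emph{residual} of a nonconstant term by
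$$
\res(\phi)=\sum_\psi A(\phi,\psi)\,\hat M(\psi)-\hat M(\phi).
$$

\begin{algorithm}[H]
\DontPrintSemicolon
set $X=0$ and $\sigma=w(\phi)$\;
\While{$\phi\ne1$}{
add $\sigma\cdot\res(\phi)/w(\phi)$ to $X$\;
choose $\psi$ with probability $|A(\phi,\psi)|\,w(\psi)/w(\phi)$; with the remaining probability, leave the loop\;
multiply $\sigma$ by $\sign A(\phi,\psi)$ and set $\phi=\psi$\;
}
output $X$\;
\caption{One correction. {\bf Input:} a table and a term $\phi$ of degree at most $2K$.\label{alg:correct}}
\end{algorithm}

\begin{lemma}\label{lem:correct}
For any table, Algorithm~\ref{alg:correct} takes time $\tO(C^K\Delta)$, and $\hat M(\phi)+\E[X]-M(\phi)$ is negligible. If the table is $\theta$-accurate with $\theta\ge\eps/n$, then $\E[X^2]\le C^K\theta^2$.
\end{lemma}
\begin{proof}
Each iteration is the last with probability at least $\delta/4$. So the number $T$ of iterations has $\E[T^2]\le C$, and the time bound follows from Lemma~\ref{lem:system}(c).

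Regard $M-\hat M$, $\res$ and $e=e(\cdot,\emptyset)$ as vectors indexed by the nonconstant terms, and let $\bar A$ be the restriction of $A$ to these terms. Since $M(1)=\hat M(1)$, Lemma~\ref{lem:system}(a) gives
\begin{equation}\label{eq:err}
M-\hat M=\bar A(M-\hat M)+\res+e .
\end{equation}
By Lemma~\ref{lem:system}(b), $\bar A$ contracts the norm $\max_\phi|f(\phi)|/w(\phi)$ by a factor $1-\delta/4$. Hence $M-\hat M=\sum_{t\ge0}\bar A^t(\res+e)$, and the part that comes from $e$ is negligible. The expected amount added to $X$ in iteration $t+1$ is $(\bar A^t\res)(\phi)$. This proves the claim about $\E[X]$.

For a $\theta$-accurate table, \eqref{eq:err} and Lemma~\ref{lem:predict} show that every residual is at most $C^K\theta$ in absolute value. Therefore $|X|\le C^K\theta T$.
\end{proof}

An accurate table can now be used to build a more accurate one.

\begin{algorithm}[H]
\DontPrintSemicolon
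start a new, empty table\;
\For{each head $Y$ of degree at most $2K$}{
run the marking walk from $Y$ independently $\lceil C^KL/\theta\rceil$ times\;
\For{each output $B$ such that $Y\xi_B$ is a term with head $Y$ and degree at most $2K$}{
for all $T\subseteq B$, estimate $M(Y\xi_T)$ and $M(\xi_T)$ by Algorithm~\ref{alg:correct} with the old table\;
solve the triangular equations~\eqref{eq:momcum} with these estimates, and store the value obtained for $\chi(Y;B)$\;
}
}
\caption{Refining a table. {\bf Input:} a $\theta$-accurate table.\label{alg:refine}}
\end{algorithm}

In line 5, the estimate of a moment is its prediction plus the median of $CL$ averages, each of $C^K$ independent corrections.

\begin{lemma}\label{lem:refine}
Let $\eps/n\le\theta\le C^K$. With suitable constants, Algorithm~\ref{alg:refine} takes time $\tO(C^K\Delta n/\theta)$, and with high probability its output is $(\theta/2)$-accurate.
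\end{lemma}
\begin{proof}
There are $\tO(n)$ heads, and each $B$ has at most $4^K$ subsets. The time bound therefore follows from Lemma~\ref{lem:correct}. It holds whether or not the old table is accurate.

First consider the entries that are not stored. If $|\chi(Y;B)|>\theta/2$, then $p(Y,B)\ge s^{2K}\theta/4$ by Lemma~\ref{lem:find}. For a given $Y$ there are at most $4s^{-2K}/\theta\le e^{CL}$ such sets. By a union bound, with high probability line 3 finds all of them for all heads. The value $0$ is then accurate enough for every entry that is not stored.

Now fix a stored pair $(Y,B)$. We work in the algebra $\R[y_u:u\in B]/(y_u^2:u\in B)$. As norm we take the sum of the absolute values of the coefficients, which is submultiplicative. Put
$$
P=\sum_{T\subseteq B}M(Y\xi_T)\prod_{u\in T}y_u,\qquad Q=\sum_{T\subseteq B}M(\xi_T)\prod_{u\in T}y_u .
$$
By~\eqref{eq:momcum}, $\chi(Y;B)$ is the top coefficient of $PQ^{-1}$. Line 6 computes the top coefficient of $\tilde P\tilde Q^{-1}$, where $\tilde P$ and $\tilde Q$ are built from the estimates. The coefficients of $Q^{-1}$ are the numbers $\partial_T(1/G)$. So by Lemma~\ref{lem:wick}, both $P$ and $Q^{-1}$ have norm at most some $\Gamma=C^K\ge1$.

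Suppose that $\tilde P-P$ and $\tilde Q-Q$ have norm at most $\eta=\min\{\theta,1\}/(8\Gamma^3)$. A geometric series gives $\|\tilde Q^{-1}\|\le2\Gamma$, and thus $\|\tilde Q^{-1}-Q^{-1}\|\le2\Gamma^2\eta$. Hence
$$
\|\tilde P\tilde Q^{-1}-PQ^{-1}\|\le2\Gamma\eta+2\Gamma^3\eta\le\theta/2 .
$$
It is therefore enough to know each moment within $4^{-K}\eta\ge\theta/C^K$. By Lemma~\ref{lem:correct}, the bias is less than half of this, and one correction has variance at most $C^K\theta^2$. By Chebyshev's inequality, an average of $C^K$ corrections is good enough with probability at least $3/4$. At most $e^{CL}$ moments are estimated, so with high probability all the medians are good enough.
\end{proof}

\subsection{Running time}
Putting the pieces together gives the main theorem.

\begin{theorem}\label{th:main}
For every $\delta\in(0,1)$ there is $C$ such that the following holds for all Ising models with $\|J\|\le1-\delta$.
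\begin{enumerate}
\item[(I)] In Case I with $\kappa\le1/C$, one can approximate $Z$ in time $\tO\big(\Delta\,n^{4/3}\eps^{-2/3}(n/\eps)^{C/\ln(1/\kappa)}\big)$.
\item[(II)] In Case II with $\Delta\ge C$, one can approximate $Z$ in time $\tO\big(n^{4/3}\eps^{-2/3}(n/\eps)^{C/\ln\Delta}\big)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\theta_*=(\eps^2/n)^{1/3}\ge\eps/n$. By Lemma~\ref{lem:wick} the empty table is $C^K$-accurate. After at most $CL$ calls to Algorithm~\ref{alg:refine} we have, with high probability, a $\theta_*$-accurate table. This takes time $\tO(C^K\Delta n/\theta_*)$.

Recall the expansion~\eqref{eq:U}; we may assume $\Lambda>0$. Draw $\phi$ with probability $|\lambda_\phi|/\Lambda$, obtain $X$ from Algorithm~\ref{alg:correct}, and form $\Lambda\sign(\lambda_\phi)X$. Let $\bar X$ be the average of $N$ independent copies of this variable. Our estimate of $\E[U]$ is
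\begin{equation}\label{eq:final}
\lambda_0+\sum_\phi\lambda_\phi\hat M(\phi)+\bar X .
\end{equation}
By Lemma~\ref{lem:correct}, its bias is at most $\eps/50$ and its variance is at most $C^Kn^2\theta_*^2/N$. Since $n\theta_*^3=\eps^2$, the variance is at most $\eps^2/250$ for some $N=\lceil C^Kn/\theta_*\rceil$. Then~\eqref{eq:final} is within $\eps/5$ of its mean with probability at least $9/10$. Together with the bias and the change of $h$ in Section~\ref{sec:terms}, the error is below $\eps/4$. The median of $CL$ repetitions has this accuracy with high probability.

We do this at each node of Lemma~\ref{lem:quad} and obtain $\ln Z$ within $\eps/2\le\ln(1+\eps)$. The total time is $\tO(C^K\Delta n/\theta_*)$, and~\eqref{eq:CK} gives both bounds.
\end{proof}

When all couplings are very small, the table can be omitted.

\begin{theorem}\label{th:dense}
Under the assumptions of Theorem~\ref{th:main}(I), one can also approximate $Z$ in time $\tO(\Delta n+n^2J_{\max}^2\eps^{-2})$, where $J_{\max}=\max_{u,v}|J_{uv}|$.
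\end{theorem}

In Example~\ref{ex:graph} we have $J_{\max}\le1/\Delta$, so this is $\tO(\Delta n)$ for $\Delta\ge(n/\eps^2)^{1/3}$. Our last upper bound concerns larger alphabets, for example the Potts model.

\begin{theorem}\label{th:alphabet}
For every finite set $\Sigma$ there is $C$ with the following property. Let $(V,E)$ have maximum degree at most $\Delta$, and let
$$
Z=\sum_{\sigma\in\Sigma^V}\exp\Big(\sum_{uv\in E}J_{uv}(\sigma_u,\sigma_v)+\sum_vh_v(\sigma_v)\Big)
$$
for real-valued functions $J_{uv}$ and $h_v$. If $0<\kappa\le1/C$ and $\sum_u\max|J_{uv}|\le\kappa$ for all $v$, then one can approximate $Z$ in time~\eqref{eq:time}.
\end{theorem}

\section{Proofs}\label{sec:proofs}
\subsection{Two moment bounds}
We first show that terms of high degree have very small moments. This is what allows us to stop at degree $O(K)$.

In Case I, any $8L$ entries of a row have absolute values summing to at most $\rho^2$. For Case II, recall that a graph with $N$ vertices and minimum degree at least $3$ has a cycle shorter than $2\log_2N$. So every nonempty subgraph with at most $16\Delta L$ vertices has a vertex of degree at most $2$. Removing such vertices one by one orients the subgraph with all out-degrees at most $2$. In both cases it follows that
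\begin{equation}\label{eq:inside}
\sum_{u,v\in T}|J_{uv}|\le\rho^2|T|\qquad\text{for }|T|\le8L .
\end{equation}

\begin{lemma}\label{lem:fields}
If $1\le t=|T|\le8L$, then $\big\|\sum_{v\in T}|\ell_v|\big\|_t\le C\rho t$. In Case I we also have $\|\ell_v\|_{8L}\le C\rho$.
\end{lemma}
\begin{proof}
We begin with the same bounds for $\ell_v^\circ=\ell_v-\E\ell_v$.

In Case I, the $8L$ largest entries of row $v$ contribute at most $2\rho^2$ to $|\ell_v^\circ|$. Each other entry is at most $\rho^2/(8L)$ in absolute value, so the squares of the other entries sum to at most $\rho^2/(8L)$. Lemma~\ref{lem:subgauss} gives $\|\ell_v^\circ\|_{8L}\le C\rho$, and the triangle inequality bounds the sum over $T$.

In Case II, the set $T$ and its neighbors form a set of at most $16\Delta L$ vertices. The orientation writes the restriction of $J$ to this set as $O+O^\top$, where $O$ has absolute row sums at most $2/\Delta$ and absolute column sums at most $1$. So the restriction has operator norm at most $2\sqrt{2/\Delta}\le\rho$. Hence $|J\omega|\le\rho\sqrt t$ for $\omega\in\{-1,+1\}^T$, and Lemma~\ref{lem:subgauss} gives $\|\sum_{v\in T}\omega_v\ell_v^\circ\|_t\le C\rho t$. Taking the maximum over the $2^t$ choices of $\omega$ at most doubles this bound on the $L^t$ norm.

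In both cases $\E|\ell_v^\circ|\le C\rho$. Conditioning on the spins other than $x_v$ gives
$$
|\E\xi_v|=|\E\tanh(g_v+\ell_v)-\tanh g_v|\le\E|\ell_v|\le C\rho+(1-\delta)\max_u|\E\xi_u| .
$$
Thus $|\E\ell_v|\le\max_u|\E\xi_u|\le C\rho$, and the lemma follows.
\end{proof}

Let $\pi$ be the product measure on $\{-1,+1\}^V$ with means $m_v$. Since $g=h+Jm$, the density of $\mu$ with respect to $\pi$ is proportional to $\exp(\frac12\xi^\top J\xi)$.

\begin{lemma}\label{lem:product}
If $1\le t=|T|\le8L$, then $\E\,\big|\E[\xi_T\mid x_{V\setminus T}]\big|\le(C\rho)^t$.
\end{lemma}
\begin{proof}
Fix the spins outside $T$ and put
$$
b_v=\sum_{u\notin T}J_{vu}\xi_u,\quad H_1=\sum_{v\in T}b_v\xi_v,\quad H_2=\frac12\sum_{u,v\in T}J_{uv}\xi_u\xi_v,\quad \nu=\max\Big\{\rho,\frac1t\sum_{v\in T}|b_v|\Big\}.
$$
Then $|H_1|\le2\nu t$, and $|H_2|\le2\nu^2t$ by~\eqref{eq:inside}. With $\E_\pi$ averaging over the spins in $T$, the conditional expectation equals $F(1)/\E_\pi[e^{H_1+H_2}]$, where
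$$
F(z)=\E_\pi\big[\xi_T\exp(zH_1+z^2H_2)\big].
$$
The denominator is at least $1$ by Jensen's inequality, because $H_1$ and $H_2$ have mean zero under $\pi$.

The coefficient of $z^i$ in the exponential is a polynomial of degree $i$ in $\xi$. If $i<t$, each of its monomials misses a vertex of $T$, so its product with $\xi_T$ has mean zero. Hence $F(z)/z^t$ is entire. On the circle $|z|=1/\nu$ we have $|F(z)|\le(2e^4)^t$. If $\nu\le1$, the maximum principle bounds the conditional expectation by $(2e^4\nu)^t$. If $\nu>1$, this bound is trivial.

Finally, $\sum_{v\in T}|b_v|\le\sum_{v\in T}|\ell_v|+2\rho^2t$ by~\eqref{eq:inside}. So $\|\nu\|_t\le C\rho$ by Lemma~\ref{lem:fields}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:system}}
Set
$$
r=\delta/128,\qquad a=(1-\delta/2)r,\qquad s=\delta r/32 .
$$
We take $\rho$ so small that both $\rho$ and $\rho^2(2+1/r)$ are at most $\delta r/4$. All sets $S$ below have size at most $2D\le8L$.

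\myparagraph{Long products}
For $\phi=\xi_S$ with $|S|>D$, we let row $\phi$ of all matrices be zero. We must show that $\chi(\xi_S;B)$ is negligible for $|B|\le D/2$. Put $T=S\setminus B$, so that $|T|>D/2$. By Lemma~\ref{lem:wick}, $\chi(\xi_S;B)=\E[\xi_T\cdot\xi_{S\cap B}W_B]$. The factor $\xi_{S\cap B}W_B$ is bounded by $C^{|B|}$ and does not depend on the spins in $T$. Lemma~\ref{lem:product} gives $|\chi(\xi_S;B)|\le C^{|B|}(C\rho)^{|T|}$, which is negligible.

\myparagraph{Two identities}
The remaining rows come from the identity
\begin{equation}\label{eq:square}
\xi_u^2=(1-m_u^2)-2m_u\xi_u
\end{equation}
and from averaging over one spin. Let $f_v(z)=\tanh(g_v+z)-m_v$. Under the fields $h+y$, the conditional mean of $\xi_v$ given the other spins is $f_v(y_v+\ell_v)$. So if $v\in S$ and $S'=S\setminus\{v\}$, then $\xi_S$ and $f_v(y_v+\ell_v)\xi_{S'}$ have the same expectation under these fields. Applying $\partial_B$ gives
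\begin{equation}\label{eq:callen}
\chi(\xi_S;B)=\chi\big(f_v(\ell_v)\xi_{S'};B\big)+[v\in B]\;\chi\big(f_v'(\ell_v)\xi_{S'};B\setminus\{v\}\big),
\end{equation}
where $[\,\cdot\,]$ is the indicator of a condition.

We have $f_v(0)=0$, and $|f_v'|\le1$ on $\R$. Since $|\tanh z|\le1$ for $|\operatorname{Im}z|\le\pi/4$, Cauchy's inequality shows that at every real point the $j$th Taylor coefficients of $f_v$ and of $f_v'$ are at most $2^{j+1}$ in absolute value. Our constants satisfy
\begin{equation}\label{eq:budget}
a+\sum_{j\ge2}2^{j+1}a^j+s\sum_{j\ge0}2^{j+1}a^j\;\le\;a+16a^2+4s\;\le\;(1-\delta/4)\,r .
\end{equation}

\myparagraph{Case I}
Let $\phi=\ell_v^j\xi_S$ with $j\ge1$. Expanding one factor $\ell_v$ and using~\eqref{eq:square}, we get the pointwise identity
\begin{equation}\label{eq:expand}
\phi=\sum_{u\notin S}J_{vu}\,\ell_v^{j-1}\xi_{S\cup\{u\}}+\sum_{u\in S}J_{vu}\Big((1-m_u^2)\,\ell_v^{j-1}\xi_{S\setminus\{u\}}-2m_u\,\ell_v^{j-1}\xi_S\Big).
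\end{equation}
Its coefficients form row $\phi$ of $A$, and row $\phi$ of every $A_u$ is zero. The degree does not increase. Since $\chi$ is linear in its first argument, (a) holds with $e=0$. The left side of (b), divided by $w(\phi)$, is at most
$$
\frac{(1-\delta)r+\rho^2(1/r+2)}{a}\le\frac{1-3\delta/4}{1-\delta/2}\le1-\delta/4 .
$$

Now let $\phi=\xi_S$ with $1\le|S|\le D$, and take $v=\min S$. In~\eqref{eq:callen}, replace $f_v$ and $f_v'$ by their Taylor polynomials of degree $D$ at $0$. Their $j$th coefficients are the entries $A(\phi,\ell_v^j\xi_{S'})$ and $A_v(\phi,\ell_v^j\xi_{S'})$, respectively. All other entries of the row are zero. The new terms have degree at most $2D$, and (b) follows from~\eqref{eq:budget}. Both Taylor remainders are at most $2^{D+2}|\ell_v|^{D+1}$. By Lemmas~\ref{lem:wick} and~\ref{lem:fields},
$$
|e(\phi,B)|\le2\cdot2^{D+2}(C\rho)^{D+1}\cdot2^D\,C^{|B|},
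$$
which is negligible. For both kinds of rows, (c) is clear.

\myparagraph{Case II}
We may assume $K\ge\Delta$. Otherwise $n$ is bounded in terms of $\Delta$, and $Z$ can be computed by enumeration.

Let $\phi=\xi_S$ with $1\le|S|\le D$, and choose $v\in S$ with at most two neighbors in $S$. For $f\in\{f_v,f_v'\}$ we use the exact multilinear expansion $f(\ell_v)=\sum_T\hat f(T)\xi_T$, where $T$ ranges over the sets of neighbors of $v$. Substitute it into~\eqref{eq:callen} and remove squares by~\eqref{eq:square}. This defines row $\phi$ of $A$ and of $A_v$, and (a) holds with $e=0$. The new terms have degree at most $D+\Delta\le2D$. Part (c) holds because $\Delta$ is constant.

It remains to check (b). Let $\nabla_u$ take half the difference between the values at $x_u=1$ and $x_u=-1$. Then $\hat f(T)=\E_\pi[(\prod_{u\in T}\nabla_u)f(\ell_v)]$, and so
$$
|\hat f(T)|\le\sup_\R|f^{(|T|)}|\cdot\prod_{u\in T}|J_{vu}|,\qquad\quad|\hat f_v(\emptyset)|\le\E_\pi|\ell_v|\le\Delta^{-1/2}\le\rho .
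$$
Put $r_u=r$ for $u\notin S$ and $r_u=2+1/r$ for $u\in S$. After squares are removed from $\xi_T\xi_{S'}$, the $w$-weighted sum of its absolute coefficients is at most $r^{|S|-1}\prod_{u\in T}r_u$. By the choice of $v$,
$$
a':=\sum_u|J_{vu}|r_u\le(1-\delta)r+\rho^2(2+1/r)\le a-\rho .
$$
Also $j!\sum_{|T|=j}\prod_{u\in T}|J_{vu}|r_u\le(a')^j$. So, after division by $r^{|S|-1}$, the sets with $|T|\le1$ in the expansion of $f_v$ contribute at most $\rho+a'\le a$ to the left side of (b). The other contributions are bounded by the two sums in~\eqref{eq:budget}. This proves (b). \qed

\subsection{Proof of Theorem~\ref{th:dense}}
We use the estimate~\eqref{eq:final} with the empty table. Its bias is still at most $\eps/50$, by Lemma~\ref{lem:correct}. Now $\hat M$ vanishes on nonconstant terms, so $\res(\phi)=A(\phi,1)$. Since $f_v(0)=0$, this entry can be nonzero only for $\phi=\ell_v\xi_u$, where it equals $J_{vu}(1-m_u^2)$. Such a term has weight $ar$. Hence $\E[X^2]\le CJ_{\max}^2$, and $N=\lceil Cn^2J_{\max}^2/\eps^2\rceil$ corrections suffice.

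After $\tO(\Delta n)$ preprocessing, each step of Algorithm~\ref{alg:correct} takes time $\tO(1)$. Indeed, the only long sum is the first one in~\eqref{eq:expand}. We sample from it by binary search in the prefix sums of $|J_{vu}|$, skipping the at most $2K$ vertices of $S$. \qed

\subsection{Proof of Theorem~\ref{th:alphabet}}
Here $\delta=1/2$, the constants depend on $|\Sigma|$, and $\rho^2=|\Sigma|\kappa$. For an index $i=(v,c)\in V\times\Sigma$ let $x_i=[\sigma_v=c]$. The exponent is then $\frac12x^\top Jx+h^\top x$, where $\|J\|\le\rho^2$ and $J$ vanishes between indices of the same vertex.

The role of $\tanh$ is played by the functions $e^{z_c}/\sum_{c'}e^{z_{c'}}$. They are bounded by $2$ when all $|\operatorname{Im}z_{c'}|\le1$, so their Taylor coefficients at real points are bounded by $2$. In particular the mean-field iteration contracts, and we can define $m_i$, $\xi_i$, $\ell_i$ and $f_i$ as before. Now $|\ell_i|\le\rho^2$ always.

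The sets $S$, $B$ and $T$ are sets of indices with at most one index per vertex. In a term, $\ell_v^j$ is replaced by a monomial of degree $j$ in $(\ell_{v,c})_{c\in\Sigma}$. There are still $\tO(n)$ heads. In Lemma~\ref{lem:quad}, $2\cosh h_v$ becomes $\sum_ce^{h_v(c)}$. With these conventions, the proofs of Lemmas~\ref{lem:quad} and~\ref{lem:wick} and the arguments in Section~\ref{sec:main} depend on the model only through Theorem~\ref{th:zeros} and Lemma~\ref{lem:system}. We verify the analogues of these two statements.

\myparagraph{Absence of zeros}
Multiply the couplings by a complex $\beta$ with $|\beta|\le2$, and allow $|\operatorname{Im}h_v(c)|\le1$. Each sum $\sum_ce^{h_v(c)}$ is nonzero, and the normalized single-site weights have absolute values summing to at most $2$. Expanding $\prod_{uv\in E}(1+(e^{\beta J_{uv}}-1))$ gives a polymer model whose polymers are the connected edge sets. A polymer $\gamma$ with $k$ edges has at most $2k$ vertices, and its weight satisfies $|W(\gamma)|\le16^k\prod_{uv\in\gamma}\max|J_{uv}|$. If $\gamma$ contains $v$, it is the image of one of at most $4^k$ plane trees rooted at $v$, under a map that is bijective on edges. Therefore
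$$
\sum_{\gamma\ni v}|W(\gamma)|\,e^{|V(\gamma)|}\le\sum_{k\ge1}(64e^2\kappa)^k\le1 .
$$
By the Koteck\'y--Preiss criterion~\cite{KP}, this inequality for all $v$ implies that the partition function is nonzero.

\myparagraph{The linear system}
We follow Case I, taking $r=1$ and $a=s$ small. Identity~\eqref{eq:square} becomes
$$
\xi_i\xi_{i'}=[i=i'](\xi_i+m_i)-m_i\xi_{i'}-m_{i'}\xi_i-m_im_{i'}
$$
for indices $i,i'$ of one vertex. So expanding a factor $\ell_{v,c}$ gives an exact row whose weighted sum is at most $(C\rho^2/a)\,w(\phi)$.

In~\eqref{eq:callen}, the second summand uses the partial derivative with respect to the index of $B$ at $v$, if there is one. The Taylor polynomials of total degree $D$ give row $\phi$ of $A$ and of the matrices $A_{(v,c)}$. Since $f_i(0)=0$, the weighted sum of this row is at most $C(a+s)\,w(\phi)$. Choosing first $a$ and then $\rho$ small gives (b). Each row has $\tO(\Delta)$ explicit entries, which gives (c).

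For (a), the Taylor remainders are at most $(C\rho^2)^{D+1}$ pointwise. For long products, we condition on the spins outside the vertices of $T$. Then $|H_1|,|H_2|\le C\rho^2t$, and the proof of Lemma~\ref{lem:product} applies with $\nu=\rho$. So all errors are negligible. \qed

\section{Lower bound}\label{sec:lower}
The algorithms of~\cite{AFFGW,CCLZ} write $Z$ as a product of $n$ marginals. For constant $\eps$, they estimate each marginal with variance $O(1/n)$ by its own local procedure. We show that this task has no solution with a saving independent of the degree. The statement concerns single marginals, and is not a lower bound for approximating $Z$.

A \emph{local estimator} for a vertex $v$ is a randomized algorithm that knows $J$, reads entries of $h$ adaptively, and outputs an estimate of $\E[x_v]$. We draw $h$ uniformly from $\{-1,+1\}^V$. The \emph{cost} of the estimator is the expected number of entries it reads, and its \emph{error} is the root mean square error.

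\begin{theorem}\label{th:lower}
Let $\alpha\in(0,1)$, and let $d\ge2$ and $k\ge1$ be integers. There is a matrix $J$ on $d^k$ vertices, with $\Delta=2d$ and $\|J\|\le\alpha$, such that for every vertex, every local estimator of cost at most $d^k/4$ has error at least
$$
\frac1{30}\left(\frac{\alpha}{30\sqrt d}\right)^k .
$$
\end{theorem}

Fix $\alpha$ and $d$, choose the largest $k$ for which this bound exceeds $n^{-1/2}$, and take $\lfloor n/d^k\rfloor$ disjoint copies of the instance. Error $n^{-1/2}$ then costs $n^{1-O(1/\ln\Delta)}$ at every vertex, and $n^{2-O(1/\ln\Delta)}$ in total. In contrast, for small $\alpha$, Lemmas~\ref{lem:correct} and~\ref{lem:refine} with $\theta=n^{-1/3}$ give all $n$ marginals with this error in time $n^{4/3+O(1/\ln(1/\alpha))}$. The gain comes from sharing one table among all vertices.

\begin{proof}
Take the de Bruijn graph on $\{1,\ldots,d\}^k$, in which $(c_1,\ldots,c_k)$ is joined to all strings $(c_2,\ldots,c_k,c)$. Delete loops and repeated edges. The degrees are at most $2d$ and the diameter is at most $k$. Give every edge the coupling $\beta=\alpha/(2d)$. We claim that for all $h\in[-1,1]^V$ and all $u,v$,
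\begin{equation}\label{eq:covlower}
\Cov(x_u,x_v)\ge b:=\frac1{15}\left(\frac\beta{15}\right)^k .
\end{equation}

Choose a shortest path from $v$ to $u$, and condition on the spins off the path. The couplings are positive, so the conditional means of $x_u$ and $x_v$ are increasing functions of those spins. By the FKG inequality~\cite{FKG}, these two means have nonnegative covariance. It is therefore enough to prove~\eqref{eq:covlower} for the conditional law.

The path is induced, so its spins form a Markov chain. The mean of a spin, given that the previous one equals $x'$, is $\tanh(c+\beta x')$ for some $c$ with $|c|+\beta\le2$. This is an affine function of $x'\in\{-1,+1\}$ with slope at least $\beta/\cosh^22\ge\beta/15$. Similarly, $x_v$ has variance at least $1/15$. The covariance is the product of this variance and at most $k$ slopes, which proves~\eqref{eq:covlower}.

Put $F(h)=\E[x_v]$. Then $\partial F/\partial h_u=\Cov(x_u,x_v)\ge b$. By Markov's inequality, with probability at least $1/2$ the estimator leaves at least $d^k/2$ entries unread. Condition on such a run, including the random choices of the estimator. The unread entries are still independent uniform signs, and $Fh_u$ has conditional mean at least $b$ for each of them. By Bessel's inequality, the conditional variance of $F$ is at least $b^2d^k/2$. So the mean square error is at least $b^2d^k/4$, as required.
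\end{proof}

\end{document}
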